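\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\prk}{prk}

\title[On the embedding class of space forms]{On the embedding class of complex and quaternionic space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Isometric embedding, embedding class, Gauss equation, tensor rank, vertex algebra}
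\subjclass[2020]{53B25; 53C35, 15A69, 17B69}

\begin{document}

\begin{abstract}
The embedding class of a Riemannian manifold is the least codimension of a local isometric immersion into a flat space of any signature. For complex and quaternionic projective $n$-space, the classical lower bounds are linear in $n$ and the classical upper bounds are quadratic. We show that, up to constant factors, the class of these spaces and of their hyperbolic duals is given by a decomposition problem for one tensor of order four. A residue identity in the Heisenberg vertex algebra then shows that the class is $O(n^{2\sqrt3-2}\log^{10}n)$, where $2\sqrt3-2=1.464\ldots$, and a recent theorem on spectral points of tensors shows that the exponent cannot be smaller than $\sqrt2=1.414\ldots$. For Euclidean targets, we prove that codimension $O(n^{1.7})$ suffices locally.
\end{abstract}

\maketitle

\section{Introduction}\label{section: intro}

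Let $\bbR^{p,q}$ denote the flat space of signature $(p,q)$, and let $M$ be a homogeneous Riemannian manifold of dimension $m$ with metric $g$. An isometric immersion of an open set $U\subseteq M$ into $\bbR^{p,q}$ amounts to an expression
\begin{equation}\label{eqn: metric decomposition}
g=df_1^2+\cdots+df_p^2-df_{p+1}^2-\cdots-df_{p+q}^2
\end{equation}
with smooth functions $f_i$ on $U$. The least value of $p+q-m$, over all nonempty $U$, is the \emph{embedding class} $\cl(M)$ (see \cite{Eis}). Requiring $q=0$ gives the \emph{Euclidean class} $\cl_+(M)$. By the Janet--Cartan Theorem (\cite{Jan,Car}), we have $\cl(M)\le\cl_+(M)\le m(m-1)/2$.

We study the growth of these numbers for the projective spaces $\bbK P^n$ and the hyperbolic spaces $\bbK H^n$, where $\bbK=\bbC$ or $\bbH$. Sending a line to its Hermitian projector gives the canonical embedding of $\bbK P^n$ (\cite{Kob}), and lower bounds were obtained by Agaoka and Kaneda (\cite{AK06}). Together, these give
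\begin{equation}\label{eqn: known bounds}
2n-2\le\cl_+(\bbC P^n)\le n^2,\qquad 4n-3\le\cl_+(\bbH P^n)\le 2n^2-n .
\end{equation}
Neither side of \eqref{eqn: known bounds} has the correct order of growth. We locate the growth exponent of $\cl$ in an interval of length less than $0.05$, although we do not determine it exactly.

\subsection{Motivations}
The problem is classical in differential geometry, and it is close to a problem in algebraic complexity.

\emph{\underline{Symmetric spaces}.} The canonical embedding has the least possible dimension, even locally, for the symplectic groups (\cite{AK98}), the quaternionic projective plane and the Cayley plane (\cite{AK04}). It is natural to ask whether the same holds for $\bbK P^n$. For large $n$, it fails by a power of $n$.

\emph{\underline{The Gauss equation}.} The lower bounds in \eqref{eqn: known bounds} use the Gauss equation at one point. An immersion must also satisfy the Codazzi and Ricci equations, and in small codimension the system is heavily overdetermined. For our spaces and targets of arbitrary signature, the additional equations turn out to cost only a constant factor.

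\emph{\underline{Sums of squares}.} Hurwitz's problem asks how many squares of bilinear forms are needed to express $(\sum x_i^2)(\sum y_j^2)$. After polarization, one has to write a product of two scalar products as a sum of two tensors, each having one flattening of small rank (see \cite{HWY}). The Gauss equation leads to the same problem with a condition on a third flattening.

\subsection{Main contributions and structure of the paper}
Section \ref{section: preliminaries} defines two tensor invariants $r(m)$ and $R(m)$ and proves two lemmas that turn tensor decompositions into embeddings. Section \ref{section: upper bounds} contains the upper bounds. For $M=\bbK P^n$ or $\bbK H^n$, our main result, Thm.~\ref{thm: main}, and its Euclidean counterpart, Thm.~\ref{thm: euclidean}, state that
\[
\cl(M)=O\bigl(n^{2\sqrt3-2}\log^{10}n\bigr),\qquad \cl_+(M)=O(n^{1.7}).
\]
The first bound is attained by an embedding of all of $\bbK H^n$, respectively of the complement of a hyperplane in $\bbK P^n$. In Section \ref{section: lower bounds}, Cor.~\ref{cor: equivalence} shows that $\cl(M)=\Theta(r(n))$, and Cor.~\ref{cor: lower} deduces $\cl(M)\ge n^{\sqrt2-o(1)}$. Section \ref{section: conclusions} discusses the remaining gaps, and the Appendix (Section \ref{appendix}) recalls what we need about vertex algebras.

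Thm.~\ref{thm: main}, Cor.~\ref{cor: equivalence} and the weaker bound $\cl_+(M)=O(n^{1.85})$ rest on classical results only. The exponent $1.7$ and Cor.~\ref{cor: lower} each use one theorem from a recent preprint; these are stated in Section \ref{subsec: quoted}.

Some of the ingredients have close precedents. The Clifford algebra identity in Prop.~\ref{prop: clifford} is a form of Hrube\v{s}'s subquadratic solution of Hurwitz's problem over $\bbC$ (\cite{Hru}), and the polynomial method behind it is his. Comparing the diagonals of a rectangle with its sides under a planar spectral point appears in \cite{LZ}. Decompositions along two or three cuts, and bounds on them from spectral points, are the subject of \cite{Cuts}. We claim no novelty for tensor statements that involve only two flattenings, such as Prop.~\ref{prop: two cuts}. The difficulty addressed here is that one summand must have small rank along two cuts \emph{at once}.

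\section{Notation and Preliminaries}\label{section: preliminaries}

Vector spaces are real unless stated otherwise. A tensor is a four-linear form $T$ on $V_1\times V_2\times V_3\times V_4$. A \emph{restriction} of $T$ is obtained by composing it with a linear map in each argument, and $T\boxtimes T'$ denotes the Kronecker product. For $j=2,3,4$, let $\rk_{1j}(T)$ be the rank of the flattening that separates the arguments $1,j$ from the other two. This rank is multiplicative under $\boxtimes$.

We also need a finer quantity. Let $\prk_{12}(T)$ be the least $R$ such that
\begin{equation}\label{eqn: prk}
T(v_1,v_2,v_3,v_4)=\sum_{\rho,\tau=1}^R c_{\rho\tau}\,a_\rho(v_1)b_\rho(v_2)\,a'_\tau(v_3)b'_\tau(v_4)
\end{equation}
for some linear forms $a_\rho,b_\rho,a'_\tau,b'_\tau$ and constants $c_{\rho\tau}$. Define $\prk_{13}$ and $\prk_{14}$ in the same way. All these quantities are subadditive and do not increase under restriction.

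\begin{remark}\label{remark: real}
If a real tensor has an expression \eqref{eqn: prk} over $\bbC$, then it has one over $\bbR$ with $4R$ in place of $R$. Indeed, split each linear form into its real and imaginary parts, expand, and take the real parts of the resulting coefficients.
\end{remark}

\subsection*{Notation}
Let $\Omega_m(v_1,v_2,v_3,v_4)=\langle v_1,v_2\rangle\langle v_3,v_4\rangle$ on $(\bbR^m)^4$. Define $r(m)$ to be the least $r$ for which there is a decomposition
\begin{equation}\label{eqn: three cuts}
\Omega_m=A+B,\qquad \rk_{13}(A)\le r,\quad \rk_{14}(B)\le r,\quad \rk_{12}(B)\le r .
\end{equation}
Define $R(m)$ in the same way with $\prk$ in place of $\rk$. Both functions are nondecreasing.

From now on $M$ is $\bbK P^n$ or $\bbK H^n$, with $n\ge2$, and $m=n\dim_\bbR\bbK$. Put $\eps=1$ in the projective case and $\eps=-1$ in the hyperbolic case. Products of $1$-forms are symmetric products.

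\subsection{The metric of a space form}
Give $\bbK^{n+1}$ the Hermitian form $(w,w')=\eps\bar w_0w'_0+\sum_{j\ge1}\bar w_jw'_j$. Then $M$ is the quotient of the quadric $(w,w)=\eps$ by the unit scalars. Its metric, the squared length of the horizontal part of $dw$, is $(dw,dw)-\eps|(w,dw)|^2$.

On $U=\{x\in\bbK^n=\bbR^m:\eps|x|^2<1\}$ we use the section $w=(w_0,x)$, where $w_0=\sqrt{1-\eps|x|^2}$. This chart covers all of $\bbK H^n$, and the complement of a hyperplane in $\bbK P^n$. The form $(w,dw)$ is purely imaginary, so it equals the imaginary part of $\sum_j\bar x_j\,dx_j$. Hence
\begin{equation}\label{eqn: metric}
g=|dx|^2+\eps\,dw_0^2-\eps\sum_a\alpha_a^2,\qquad \alpha_a=\langle x,J_a\,dx\rangle ,
\end{equation}
where the $J_a$ are real $m\times m$ matrices and the sum has at most three terms.

\subsection{Two lemmas on quadratic differentials}
Fix linear maps $y_j:\bbR^m\to V_j$. For a tensor $T$ and $i\ne j$, let $q_{ij}(T)$ be the quadratic differential obtained from $T(y_1,y_2,y_3,y_4)$ by replacing $y_i,y_j$ with $dy_i,dy_j$. For $S\subset\{1,2,3,4\}$, set
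\[
Q_S(T)=\sum_{i\in S,\ j\notin S}q_{ij}(T).
\]
Suppose $T=\sum_k\varphi_k\psi_k$, where $\varphi_k$ is multilinear in the arguments from $S$ and $\psi_k$ is multilinear in the others. The Leibniz rule gives
\begin{equation}\label{eqn: leibniz}
Q_S(T)=\sum_k d\bigl(\varphi_k(y)\bigr)\,d\bigl(\psi_k(y)\bigr).
\end{equation}

\begin{lemma}\label{lemma: identity}
Let $\alpha=\langle x,J\,dx\rangle$ and $(y_1,y_2,y_3,y_4)=(x,Jx,x,Jx)$. If $\Omega_m=A+B$, then
\begin{equation}\label{eqn: identity}
2\alpha^2=Q_2(A)+Q_4(A)-Q_1(B)-Q_3(B)-Q_{13}(A)+Q_{12}(B)+Q_{14}(B).
\end{equation}
\end{lemma}
\begin{proof}
We have $\alpha^2=q_{24}(\Omega_m)$ and $Q_{13}=Q_{24}=Q_2+Q_4-2q_{24}$. Thus
\[
2\alpha^2=(Q_2+Q_4-Q_{13})(A)+(Q_2+Q_4-Q_{13})(B).
\]
Each pair $\{i,j\}$ is separated by exactly two of the three partitions into pairs. Therefore $Q_{12}+Q_{13}+Q_{14}=2\sum_{i<j}q_{ij}=Q_1+Q_2+Q_3+Q_4$. Use this to eliminate $Q_{13}(B)$.
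\end{proof}

The next lemma removes negative squares from \eqref{eqn: metric decomposition}, at the cost of shrinking the domain. It iterates the familiar device of bending a coordinate line into a plane curve without changing its length.

\begin{lemma}\label{lemma: positivity}
Let $g$ be a Riemannian metric near $0\in\bbR^m$. Let $E_0$ be the space of affine functions. For $j=1,\dots,N$, let $E_j=E_{j-1}+\bbR f_j(\psi_j)$, where $\psi_j\in E_{j-1}$ and $f_j$ is a smooth function of one variable defined near $\psi_j(0)$. Suppose that $g$ is a finite sum of terms $d\varphi\,d\psi$ with $\varphi,\psi\in E_N$. Then a neighborhood of $0$ embeds isometrically in the Euclidean space $\bbR^{m+2N}$.
\end{lemma}
\begin{proof}
Translate the argument of $f_j$ and subtract an affine function from $f_j$, so that $\psi_j(0)=0$ and $f_j(0)=f_j'(0)=0$. This does not change the spaces $E_j$. Put $u_j=f_j(\psi_j)$. Then $u_j$ and $du_j$ vanish at $0$, and $\psi_j=\ell_j(x,u)$ for a linear form $\ell_j$ on $\bbR^m\times\bbR^N$.

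By hypothesis $g=\beta(dx,du)$ for a quadratic form $\beta$ with constant coefficients. Evaluating at $0$ shows that $\beta(\xi,0)$ is positive definite. So $\beta(\xi,\eta)+K|\eta|^2$ is positive definite for large $K$, and then
\[
\beta'(\xi,\eta)=\beta(\xi,\eta)+K|\eta|^2-\delta\sum_j\ell_j(\xi,\eta)^2
\]
is positive definite for small $\delta>0$. Near $0$, the functions
\[
s_j=\int_0^{\psi_j}\sqrt{\delta-Kf_j'(t)^2}\,dt
\]
are smooth and satisfy $ds_j^2=\delta\,d\psi_j^2-K\,du_j^2$. Hence $g=\beta'(dx,du)+\sum_jds_j^2$, and $(x,u,s)$ is an isometric embedding into $(\bbR^{m+N},\beta')\times\bbR^N$.
\end{proof}

\subsection{Two results from algebraic complexity}\label{subsec: quoted}
We quote both results in the form in which they are stated in \cite{LZ}. Let $\omega(1,\kappa,1)$ be the exponent of the tensor rank, over $\bbC$, of multiplying an $N\times N^\kappa$ matrix by an $N^\kappa\times N$ matrix.

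\begin{theorem}[{\cite[Cor.~2]{VW}; \cite[Thm.~C]{LZ}}]\label{thm: rectangular}
For $\frac12\le\kappa\le1$, we have $\omega(1,\kappa,1)=1+\kappa+\frac1{4\kappa}$.
\end{theorem}

We only use the upper bound. Next, consider complex tensors whose factors are indexed by a finite set $X$. A \emph{spectral point} is a nonnegative function $\phi$ on such tensors that is monotone under restriction, additive under direct sum, multiplicative under $\boxtimes$, and equal to $1$ on the scalar $1$. It satisfies $\phi(T+T')\le\phi(T)+\phi(T')$, because a sum is a restriction of a direct sum. For distinct $x,y\in X$, let $I_{xy}(d)$ be the $d\times d$ identity matrix on the factors $x,y$, with all other factors one-dimensional.

\begin{theorem}[{\cite[Thm.~1.1]{OAI}; \cite[Thm.~A]{LZ}}]\label{thm: planar}
Let $X\subset\bbR^2$ be finite and not collinear, and let $W$ be half the perimeter of its convex hull. There is a spectral point $\phi$ on $X$ such that $\phi(I_{xy}(2))=2^{|x-y|/W}$ for all distinct $x,y\in X$.
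\end{theorem}

Comparing powers of $d$ with powers of $2$ gives $\phi(I_{xy}(d))=d^{|x-y|/W}$ for every $d\ge1$.

\section{Upper bounds for the embedding class}\label{section: upper bounds}

We first bound the two classes in terms of $r(m)$ and $R(m)$. We then estimate $r(m)$ with a vertex algebra and $R(m)$ with a Clifford algebra.

\subsection{Bounds via tensor decompositions}

\begin{proposition}\label{prop: reduction}
The chart $U$ has a real analytic isometric embedding into a flat space with codimension at most $18\,r(m)+24m+1$. Moreover, $\cl_+(M)\le120\,R(m)+2m+2$.
\end{proposition}
\begin{proof}
Take a decomposition \eqref{eqn: three cuts} with $r=r(m)$. By \eqref{eqn: leibniz}, each of the first four terms on the right of \eqref{eqn: identity} is a sum of at most $m$ products $d\varphi\,d\psi$, where $\varphi,\psi$ are polynomials. Each of the last three is a sum of at most $r$ such products. So $\sum_a\alpha_a^2$ is a sum of at most $3(4m+3r)$ products. Substitute this in \eqref{eqn: metric} and use $4\,d\varphi\,d\psi=d(\varphi+\psi)^2-d(\varphi-\psi)^2$. We obtain an expression \eqref{eqn: metric decomposition} on $U$ with at most $m+1+6(4m+3r)$ functions. The coordinates $x_i$ are among them, so these functions define an embedding.

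For the second bound, take a decomposition attaining $R=R(m)$. We apply Lemma \ref{lemma: positivity}, calling the passage from $E_{j-1}$ to $E_j$ a step. The function $w_0$ can be adjoined in $m+1$ steps. The product of two functions that are already present can be adjoined in two steps, by squaring their sum and their difference.

Let $T$ be as in \eqref{eqn: prk}, and put $P_\rho=a_\rho(y_1)b_\rho(y_2)$ and $P'_\tau=a'_\tau(y_3)b'_\tau(y_4)$. By \eqref{eqn: leibniz},
\[
Q_{12}(T)=\sum_{\rho,\tau}c_{\rho\tau}\,dP_\rho\,dP'_\tau,\qquad
Q_1(T)=\sum_\rho d\bigl(a_\rho(y_1)\bigr)\,d\Bigl(b_\rho(y_2)\sum_\tau c_{\rho\tau}P'_\tau\Bigr).
\]
Thus $Q_{12}(T)$ requires $2R$ products, after which $Q_1(T)$ requires $R$ more. The same holds with the arguments permuted. So the last three terms of \eqref{eqn: identity} require $6R$ products in total, and the first four require $4R$ more. Each $\alpha_a^2$ therefore takes at most $20R$ steps, and the lemma applies with $N\le60R+m+1$.
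\end{proof}

\subsection{Bounds in arbitrary signature}

Let $F=\bbR[t_1,t_2,\dots]$, graded by $\deg t_k=k$. The dimension of $F_\ell$ is the partition number $p(\ell)$. With $c=\pi\sqrt{2/3}$, we have (\cite[Thm.~14.5]{Apo}, \cite{HR})
\begin{equation}\label{eqn: partitions}
p(\ell)\le e^{c\sqrt\ell},\qquad p(\ell)\sim\frac{e^{c\sqrt\ell}}{4\sqrt3\,\ell}.
\end{equation}
The saving comes from the square root in \eqref{eqn: partitions}: the space $F_{a+b}$ is much smaller than $F_a\otimes F_b$. The following lemma is derived in the Appendix from standard properties of the vertex algebra structure on $F$.

\begin{lemma}\label{lemma: correlator}
For $a,b\ge1$, there is a rational function $G_{a,b}(z)$, with values in the four-linear forms on $F_a\times F_a\times F_b\times F_b^*$ and with no finite poles other than $0$ and $1$, whose expansions are as follows.
\begin{enumerate}
\item At $0$, we have $G_{a,b}(z)=z^{-2a}(\Theta_{a,b}+O(z))$, where $\Theta_{a,b}$ is the product of a nondegenerate pairing of $v_1,v_2$ and a nondegenerate pairing of $v_3,v_4$.
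\item At $1$, we have $G_{a,b}(z)=\sum_{\ell\ge0}(z-1)^{\ell-a-b}\,T_\ell$ with $\rk_{14}(T_\ell)\le p(\ell)$.
\item At $\infty$, we have $G_{a,b}(z)=\sum_{\ell\ge0}z^{b-a-\ell}\,T'_\ell$ with $\rk_{13}(T'_\ell)\le p(\ell)$.
\end{enumerate}
\end{lemma}

The residue theorem expresses $\Theta_{a,b}$ through the tensors $T_\ell$ and $T'_\ell$, which takes care of two of the three flattenings in \eqref{eqn: three cuts}. To control $\rk_{12}$ as well, we take $a\ne b$, so that one of the two pairs of spaces is small. We restore the balance by multiplying with a second copy in which $a$ and $b$ are exchanged. The two copies must share the variable $z$.

\begin{proposition}\label{prop: fock}
For every $N\ge1$, we have $r\bigl(p(N)p(3N)\bigr)\le64N^2e^{4c\sqrt N}$.
\end{proposition}
\begin{proof}
Let $G(z)=G_{N,3N}(z)\boxtimes G_{3N,N}(z)$. All four arguments of $G$ lie in spaces of dimension $d=p(N)p(3N)$. By Lemma \ref{lemma: correlator}, its expansions at $0$, $1$ and $\infty$ have the form
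\[
z^{-8N}(\Theta+O(z)),\qquad \sum_{\ell\ge0}(z-1)^{\ell-8N}C_\ell,\qquad \sum_{\ell\ge0}z^{-\ell}C'_\ell .
\]
Here $\Theta=\Omega_d$ in suitable bases. Both $\rk_{14}(C_\ell)$ and $\rk_{13}(C'_\ell)$ are at most $\sum_{i+j=\ell}p(i)p(j)$.

The form $z^{8N-1}G(z)\,dz$ has residue $\Theta$ at $0$, residue $\sum_{\ell<8N}\binom{8N-1}{\ell}C_\ell$ at $1$, and residue $-C'_{8N}$ at $\infty$. The residues add up to zero, so
\begin{equation}\label{eqn: residue}
\Theta=A+B,\qquad A=C'_{8N},\qquad B=-\sum_{\ell<8N}\binom{8N-1}{\ell}C_\ell .
\end{equation}
If $i+j\le8N$, then $\sqrt i+\sqrt j\le4\sqrt N$, and \eqref{eqn: partitions} gives $p(i)p(j)\le e^{4c\sqrt N}$. There are at most $64N^2$ such pairs $(i,j)$. Hence $\rk_{13}(A)$ and $\rk_{14}(B)$ satisfy the stated bound.

\begin{claim*}
We have $\rk_{12}(B)\le(16N+1)\,p(N)^4$.
\end{claim*}
\begin{quote}
\begin{proof}[Proof of Claim]
Let $z\in\bbR\setminus\{0,1\}$. The first two arguments of $G_{N,3N}(z)$ and the last two arguments of $G_{3N,N}(z)$ lie in spaces of dimension $p(N)$. So both tensors have $\rk_{12}\le p(N)^2$, and $\rk_{12}(G(z))\le p(N)^4$.

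The three expansions show that $z^{8N}(z-1)^{8N}G(z)$ is a polynomial of degree at most $16N$. By Lagrange interpolation, $G(z)$ is a combination of $16N+1$ fixed values $G(z_i)$, with scalar rational functions as coefficients. Therefore every $C_\ell$, and hence $B$, lies in the span of these values.
\end{proof}
\end{quote}

Since $p(N)^4\le e^{4c\sqrt N}$, the decomposition \eqref{eqn: residue} satisfies all three conditions in \eqref{eqn: three cuts}.
\end{proof}

\begin{theorem}\label{thm: main}
Let $M=\bbK P^n$ or $\bbK H^n$. Then
\[
\cl(M)=O\bigl(n^{2\sqrt3-2}\log^{10}n\bigr).
\]
There is a real analytic isometric embedding with this codimension defined on all of $\bbK H^n$, respectively on the complement of a hyperplane in $\bbK P^n$.
\end{theorem}
\begin{proof}
Put $\theta=4/(1+\sqrt3)=2\sqrt3-2$. For large $m$, let $N$ be least with $p(N)p(3N)\ge m$. Then $p(N-1)p(3N-3)<m$, so \eqref{eqn: partitions} gives $e^{(1+\sqrt3)c\sqrt N}=O(mN^2)$ and $N=O(\log^2m)$. By Proposition \ref{prop: fock},
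\[
r(m)=O\bigl(N^2(mN^2)^\theta\bigr)=O\bigl(m^\theta\log^{4+4\theta}m\bigr).
\]
Since $4+4\theta<10$ and $m\le4n$, Proposition \ref{prop: reduction} completes the proof.
\end{proof}

\subsection{Bounds for Euclidean targets}

To bound $R(m)$, we need flattenings whose row and column spaces lie in the span of few products of linear forms. The Clifford algebra identity below has larger flattening ranks than \eqref{eqn: residue}, but it has this property. We write $\mathrm h$ for the binary entropy function, and we use the values $\mathrm h(1/4)<0.8113$ and $\mathrm h(53/122)>0.9875$.

\begin{proposition}\label{prop: clifford}
We have $R(m)=O(m^{1.85})$. With Theorem \ref{thm: rectangular}, this improves to $R(m)=O(m^{1.7})$.
\end{proposition}
\begin{proof}
By monotonicity we may assume $m=2^{250t}$. Put $k=212t$ and $l=38t$, so that $m=2^{k+l}$. Since $4$ divides $k$, there are real symmetric matrices $\gamma_1,\dots,\gamma_{2k+1}$ of size $2^k$ that anticommute and square to the identity (see \cite{FKM}). For $I\subseteq\{1,\dots,2k+1\}$, let $\gamma_I$ be the ordered product of the $\gamma_i$ with $i\in I$, and define
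\[
\Gamma_I(v_1,v_2,v_3,v_4)=\langle v_1,\gamma_Iv_3\rangle\langle v_2,\gamma_Iv_4\rangle .
\]

\begin{claim*}
There is a linear combination $A_0$ of the $\Gamma_I$ with $|I|\le k/2$ such that $\Omega_{2^k}=A_0+B_0$, where $B_0(v_1,v_2,v_3,v_4)=A_0(v_1,v_2,v_4,v_3)$.
\end{claim*}
\begin{quote}
\begin{proof}[Proof of Claim]
Let $J$ range over the $4^k$ subsets of even size. If $J\ne\emptyset$, then $\gamma_J$ anticommutes with $\gamma_j$ for $j\in J$, so it is traceless. Hence the $\gamma_J$ form an orthogonal basis of the space of matrices, each of squared norm $2^k$. They satisfy
\[
\gamma_J^{\mathsf T}=(-1)^{|J|/2}\gamma_J,\qquad \gamma_I\gamma_J\gamma_I^{\mathsf T}=(-1)^{|I\cap J|}\gamma_J .
\]
The value of $\Gamma_I$ is the scalar product of the matrices $v_1v_2^{\mathsf T}$ and $\gamma_Iv_3v_4^{\mathsf T}\gamma_I^{\mathsf T}$. Expanding $v_3v_4^{\mathsf T}$ in the basis gives
\[
\Gamma_I=2^{-k}\sum_J(-1)^{|I\cap J|}\langle v_1,\gamma_Jv_2\rangle\langle v_3,\gamma_Jv_4\rangle .
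\]
The function $P(J)=\prod_{s=1}^{k/2}\bigl(1-\frac{|J|}{4s}\bigr)$ is a polynomial of degree $k/2$ in the signs $(-1)^{|\{i\}\cap J|}$. So $P(J)=\sum_{|I|\le k/2}f_I(-1)^{|I\cap J|}$ for some real $f_I$. Set $A_0=2^{k-1}\sum_If_I\Gamma_I$. Exchanging $v_3$ and $v_4$ multiplies the term indexed by $J$ by $(-1)^{|J|/2}$. Therefore
\[
A_0+B_0=\sum_{|J|\equiv0\ (4)}P(J)\langle v_1,\gamma_Jv_2\rangle\langle v_3,\gamma_Jv_4\rangle .
\]
In this sum $P(J)=0$ unless $J=\emptyset$, and $P(\emptyset)=1$.
\end{proof}
\end{quote}

Let $A=A_0\boxtimes\Omega_{2^l}$ and $B=B_0\boxtimes\Omega_{2^l}$, so that $\Omega_m=A+B$. Regard the arguments as $2^k\times2^l$ matrices. Then
\[
A=2^{k-1}\sum_{|I|\le k/2}f_I\sum_{a,b}(v_1^{\mathsf T}\gamma_Iv_3)_{ab}\,(v_2^{\mathsf T}\gamma_Iv_4)_{ab},
\]
and $B$ is obtained by exchanging $v_3$ and $v_4$. Moreover, $B$ is a bilinear function of the matrices $v_1v_2^{\mathsf T}$ and $v_3v_4^{\mathsf T}$.

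By a \emph{product} we mean a complex linear form in $v$ times a complex linear form in $w$. Let $R_1$ be the least number of products whose span contains all the forms
\begin{equation}\label{eqn: bilinears}
(v^{\mathsf T}\gamma_Iw)_{ab},\qquad |I|\le k/2,
\end{equation}
and let $R_2$ be the corresponding number for the entries of $vw^{\mathsf T}$. By Remark \ref{remark: real}, we have $R(m)\le4\max\{R_1,R_2\}$.

We bound $R_1$ by covering the sets $I$ with families that are cheap to handle. If a random family contains each $I$ with probability at least $\lambda$, then some $\lceil(2k+1)/\lambda\rceil$ of these families cover all the $I$. This follows from the union bound, since $2^{2k+1}e^{-(2k+1)}<1$.

\emph{First estimate.} Partition $\{1,\dots,2k+1\}$ at random into $k$ pairs and one singleton. The matrices $\gamma_K$ of the blocks $K$ commute and square to $\pm1$, so they are simultaneously diagonalizable over $\bbC$. Hence the forms \eqref{eqn: bilinears} in which $I$ is a union of blocks lie in the span of $2^{k+2l}$ products. A given set of size $i\le k/2$ is a union of blocks with probability
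\[
\binom{k}{\lfloor i/2\rfloor}\Big/\binom{2k+1}{i}=2^{-k\,\mathrm h(i/2k)+O(\log k)}\ge2^{-k\,\mathrm h(1/4)-O(\log k)} .
\]
Since $212\cdot1.8113+76<460$, we get $R_1=O(2^{460t})$. Trivially $R_2\le2^{2k+l}=2^{462t}$. As $462/250<1.85$, the first bound follows.

\emph{Second estimate.} Choose a random set $K$ of $244t$ indices. Over $\bbC$, the $\gamma_i$ with $i\in K$ generate a full matrix algebra of size $2^{122t}$. In a suitable basis, every $\gamma_I$ with $I\subseteq K$ is therefore a Kronecker product of a matrix of size $2^{122t}$ with the identity of size $2^{90t}$. Since $122t+l=160t$, the forms \eqref{eqn: bilinears} with $I\subseteq K$ are linear combinations of the entries of one matrix product. Its factors have sizes $2^{160t}\times2^{90t}$ and $2^{90t}\times2^{160t}$, and they depend linearly on $v$ and on $w$, respectively. By Theorem \ref{thm: rectangular}, $\omega(1,\frac9{16},1)=\frac{289}{144}$, so $O(2^{321.12t})$ products suffice for these forms.

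A given set of size $i\le106t$ is contained in $K$ with probability $\binom{244t}{i}/\binom{424t+1}{i}$. This decreases with $i$, so it is at least
\[
2^{(244\,\mathrm h(53/122)-424\,\mathrm h(1/4))t-O(\log t)}\ge2^{-103.05t-O(\log t)} .
\]
Hence $R_1=O(2^{424.2t})$. Since $l\le k/2$ and $\omega(1,\frac12,1)=2$, we also have $R_2\le2^{424t+o(t)}$. As $424.2/250<1.7$, the second bound follows.
\end{proof}

Propositions \ref{prop: reduction} and \ref{prop: clifford} give the following.

\begin{theorem}\label{thm: euclidean}
Let $M=\bbK P^n$ or $\bbK H^n$. Then $\cl_+(M)=O(n^{1.7})$. In particular, for large $n$, every point of $\bbK P^n$ has a neighborhood that embeds isometrically in a Euclidean space of smaller dimension than that of the canonical embedding.
\end{theorem}

\section{Lower bounds on the embedding class}\label{section: lower bounds}

We show that the passage from geometry to \eqref{eqn: three cuts} loses only a constant factor, and that the exponent in Theorem \ref{thm: main} is close to optimal.

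Let $\mathcal R$ be the curvature tensor of $M$ at a point. We say that the \emph{Gauss equation is solvable in codimension $s$} if there is a symmetric bilinear map $h$ on the tangent space, with values in an $s$-dimensional space with a nondegenerate scalar product, such that
\begin{equation}\label{eqn: gauss}
\mathcal R(X,Y,Z,W)=\langle h(X,W),h(Y,Z)\rangle-\langle h(X,Z),h(Y,W)\rangle .
\end{equation}
Let $s(M)$ be the least such $s$. The second fundamental form of an isometric immersion solves \eqref{eqn: gauss}, so $s(M)\le\cl(M)$.

\begin{proposition}\label{prop: gauss}
We have $r(\lfloor n/2\rfloor)\le s(M)+1$.
\end{proposition}
\begin{proof}
A quaternionic space form contains the complex space form with the same $n$ and $\eps$ as a totally geodesic submanifold, and \eqref{eqn: gauss} restricts to it. So we may assume $\bbK=\bbC$. Let $\sigma$ be the K\"ahler form. Then (see \cite[Ch.~IX]{KN})
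\begin{align*}
\eps\,\mathcal R(X,Y,Z,W)={}&g(X,W)g(Y,Z)-g(X,Z)g(Y,W)+\sigma(X,W)\sigma(Y,Z)\\
&-\sigma(X,Z)\sigma(Y,W)-2\sigma(X,Y)\sigma(Z,W).
\end{align*}
Choose mutually orthogonal real subspaces $V_1,\dots,V_4$ of dimension $d=\lfloor n/2\rfloor$, such that the complex structure maps $V_1$ onto $V_2$ and $V_3$ onto $V_4$. For $v_j\in V_j$, the tensor $\Omega=\sigma(v_1,v_2)\sigma(v_3,v_4)$ equals $\Omega_d$ in suitable bases.

Let $h$ solve \eqref{eqn: gauss} in codimension $s=s(M)$. For $\{j,k,l\}=\{2,3,4\}$, put $H_j=\langle h(v_1,v_j),h(v_k,v_l)\rangle$, so that $\rk_{1j}(H_j)\le s$. Evaluating \eqref{eqn: gauss} at $(v_1,v_2,v_3,v_4)$ and at $(v_1,v_3,v_2,v_4)$ gives
\[
H_4-H_3=-2\eps\,\Omega,\qquad H_4-H_2=-\eps\,\Omega .
\]
The first equation says that $\Omega=A+B$ with $A=\eps H_3/2$ and $B=-\eps H_4/2$. The second gives $\rk_{12}(B)\le s+1$, because $\rk_{12}(\Omega)=1$.
\end{proof}

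\begin{corollary}\label{cor: equivalence}
The numbers $\cl(M)$, $s(M)$ and $r(n)$ agree up to absolute constant factors.
\end{corollary}
\begin{proof}
Let $d=\lfloor n/2\rfloor$, so that $d\le n\le m\le12d$. Taking the Kronecker product of \eqref{eqn: three cuts} with $\Omega_{12}$ gives $r(12d)\le144\,r(d)$. Next, in a decomposition \eqref{eqn: three cuts} of $\Omega_d$, fix $v_1=v_2$ of length one. This writes the identity matrix of size $d$ as a sum of two matrices of rank at most $r(d)$, so $d\le2r(d)$. By Propositions \ref{prop: gauss} and \ref{prop: reduction}, we obtain $r(d)-1\le s(M)\le\cl(M)=O(r(d))$. Finally, $s(M)\ge1$ because $M$ is not flat.
\end{proof}

The next bound uses only the conditions on $\rk_{13}(A)$ and $\rk_{14}(B)$.

\begin{proposition}\label{prop: two cuts}
For $d\ge3$, we have $r(d)\ge d^{\sqrt2}\,2^{-3\sqrt{\log_2d}}$.
\end{proposition}
\begin{proof}
Take a decomposition \eqref{eqn: three cuts} of $\Omega_d$ with $r=r(d)$ and complexify it. Place the arguments $1,2,3,4$ at the points $(0,0),(1,1),(0,1),(1,0)$. For $0<u<1$, let $X$ consist of these four points and the four points
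\[
P_\pm=\bigl(\tfrac{1\pm u}2,\tfrac12\bigr),\qquad P'_\pm=\bigl(\tfrac12,\tfrac{1\pm u}2\bigr).
\]
Regard our tensors as tensors on $X$, with one-dimensional factors at the new points. Let $\phi$ be given by Theorem \ref{thm: planar}; here $W=2$. The two pairings of $\Omega_d$ lie on the diagonals of the square, so $\phi(\Omega_d)=d^{\sqrt2}$.

Join the two left corners to $P_-$ and the two right corners to $P_+$ by identity matrices of size $d$. Join $P_-$ to $P_+$ by an identity matrix of size $r$. Write $A=\sum_{k\le r}\varphi_k(v_1,v_3)\psi_k(v_2,v_4)$. Contracting with the coefficients of the $\varphi_k$ at $P_-$, and with those of the $\psi_k$ at $P_+$, shows that $A$ is a restriction of the Kronecker product of these five matrices. Each of the four outer edges has length $\frac12\sqrt{1+(1-u)^2}$, and the middle edge has length $u$. Hence
\[
\phi(A)\le d^{\sqrt{1+(1-u)^2}}\,r^{u/2}\le d^{\sqrt2\,(1-u/2+u^2/4)}\,r^{u/2}.
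\]
The points $P'_\pm$ give the same bound for $\phi(B)$. From $\phi(\Omega_d)\le\phi(A)+\phi(B)$ we obtain $r\ge2^{-2/u}d^{\sqrt2(1-u/2)}$. Take $u=(\log_2d)^{-1/2}$.
\end{proof}

Propositions \ref{prop: gauss} and \ref{prop: two cuts}, together with Theorem \ref{thm: main}, give the following.

\begin{corollary}\label{cor: lower}
For $M=\bbK P^n$ or $\bbK H^n$, we have
\[
n^{\sqrt2-o(1)}\le\cl(M)\le n^{2\sqrt3-2+o(1)} .
\]
\end{corollary}

\section{Conclusions}\label{section: conclusions}

By Corollary \ref{cor: equivalence}, the remaining gap for $\cl(M)$ is a question of linear algebra. The lower bound ignores the condition on $\rk_{12}(B)$. The upper bound pays for that condition through the unequal degrees $N$ and $3N$. We do not know whether it raises the exponent above $\sqrt2$.

For Euclidean targets the gap is wider. Lemma \ref{lemma: positivity} charges for the multiplications needed to compute the functions in \eqref{eqn: identity}, rather than for the number of these functions. We have no lower bound that reflects this cost.

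\begin{question}
Let $M=\bbK P^n$ or $\bbK H^n$.
\begin{enumerate}
\item Is $r(n)=n^{\sqrt2+o(1)}$?
\item Is the ratio $\cl_+(M)/\cl(M)$ bounded by $n^{o(1)}$?
\end{enumerate}
\end{question}

\section{Appendix}\label{appendix}

\subsection{The Heisenberg vertex algebra}
We refer to \cite{FLM,FHL} for the facts in this subsection. On $F=\bbR[t_1,t_2,\dots]$, consider the operator-valued series
\[
\mathsf a(z)=\sum_{k\ge1}\Bigl(z^{k-1}\,t_k+k\,z^{-k-1}\frac{\partial}{\partial t_k}\Bigr).
\]
For a monomial $v=t_{k_1}\cdots t_{k_s}$, let $Y(v,z)$ be the normally ordered product of the series $\mathsf a^{(k_i-1)}(z)/(k_i-1)!$. Normal ordering means that all differentiations in the $t_k$ are applied before all multiplications. Extended linearly in $v$, this makes $F$ a vertex operator algebra. For $v\in F_a$ and $w\in F_b$, we have
\[
Y(v,z)w=\sum_{\ell\ge0}z^{\ell-a-b}\mu_\ell(v,w),
\]
where $\mu_\ell:F_a\times F_b\to F_\ell$ is bilinear. Moreover, $\mu_a(v,1)=v$.

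We use the rationality, commutativity and associativity properties (\cite[\S\S3.2--3.3]{FHL}). For $v_1,v_2,v_3\in F$ and $v_4$ in the graded dual of $F$, they state that the three series
\begin{gather*}
\langle v_4,Y(v_3,z_3)Y(v_2,z_2)v_1\rangle,\qquad \langle v_4,Y(Y(v_2,z_2-z_3)v_3,z_3)v_1\rangle,\\
\langle v_4,Y(v_2,z_2)Y(v_3,z_3)v_1\rangle
\end{gather*}
are expansions of one rational function, whose poles lie on $z_2z_3(z_2-z_3)=0$. The expansions are valid for $|z_3|>|z_2|>0$, for $|z_3|>|z_2-z_3|>0$, and for $|z_2|>|z_3|>0$, respectively.

\subsection{The four-point function}

\begin{proof}[Proof of Lemma \ref{lemma: correlator}]
Let $v_1,v_2\in F_a$, $v_3\in F_b$ and $v_4\in F_b^*$. Define $G_{a,b}(z)(v_1,v_2,v_3,v_4)$ to be the rational function above, evaluated at $z_2=z$ and $z_3=1$. Its expansions at $0$, $1$ and $\infty$ are, respectively,
\begin{align*}
&\sum_{\ell\ge0}z^{\ell-2a}\,\bigl\langle v_4,\mu_b(v_3,\mu_\ell(v_2,v_1))\bigr\rangle,\\
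&\sum_{\ell\ge0}(z-1)^{\ell-a-b}\,\bigl\langle v_4,\mu_b(\mu_\ell(v_2,v_3),v_1)\bigr\rangle,\\
&\sum_{\ell\ge0}z^{b-a-\ell}\,\bigl\langle v_4,\mu_b(v_2,\mu_\ell(v_3,v_1))\bigr\rangle .
\end{align*}
In the second line, the $\ell$-th coefficient depends on $(v_2,v_3)$ only through an element of $F_\ell$. In the third line, the same holds for $(v_1,v_3)$. This proves (2) and (3).

In the first line, $\mu_0(v_2,v_1)\in F_0=\bbR$, so the leading coefficient is $\mu_0(v_2,v_1)\langle v_4,v_3\rangle$. It remains to check that $\mu_0$ is nondegenerate on $F_a\times F_a$. A term of $Y(v,1)w$ that involves a multiplication has no constant part. Therefore $\mu_0(v,w)$ is the constant term of $v(D_1,D_2,\dots)w$, where
\[
D_k=(-1)^{k-1}\sum_{j\ge1}S_{kj}\frac{\partial}{\partial t_j},\qquad S_{kj}=\frac{(k+j-1)!}{(k-1)!\,(j-1)!}.
\]
The matrix $S$ is the Gram matrix of the functions $x^{k-1}/(k-1)!$ for the measure $xe^{-x}dx$ on $(0,\infty)$, so it is positive definite. Apply the graded automorphism $t_k\mapsto(-1)^{k-1}t_k$ to the first argument of $\mu_0$. The result is the scalar product induced by $S$ on the symmetric algebra $F$. It is positive definite, so its restriction to $F_a$ is nondegenerate. This proves (1).
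\end{proof}

\end{document}
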